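# Bi-Lipschitz regularity at the critical curvature exponent in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an integral $n$-varifold with area ratio close to one and mean curvature small in $L^n$ has a bi-Lipschitz $W^{2,n}$ parametrization with continuous metric. Consequently, graphs of $W^{2,n}$ functions are Lipschitz manifolds, and a complete immersed $n$-manifold with $\int|A|^n$ small is embedded and bi-Lipschitz to $\mathbb R^n$. These statements were known for $n=2$, by work of Bi–Zhou, Toro and Müller–Šverák. We also answer a question of G. C. David and Vellis on critical Menger curvature.

## 1. Introduction

Let $A$ and $H$ be the second fundamental form and mean curvature of an $n$-dimensional submanifold of $\mathbb R^N$. The integrals $\int|A|^n$ and $\int|H|^n$ are scale invariant. Do they control bi-Lipschitz coordinates?

### Previous results

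* **Supercritical exponents.** If $H\in L^p$ with $p>n$ and the area ratio is close to one, a varifold is locally a $C^{1,1-n/p}$ graph (Allard [1]) of class $W^{2,p}$ (Duggan [6]).
* **Dimension two.** Toro [17] proved that graphs of $W^{2,2}$ functions are Lipschitz manifolds. Müller and Šverák [13] obtained conformal bi-Lipschitz parametrizations, also for complete surfaces with $\int|A|^2$ small. Bi and Zhou [2] proved the corresponding theorem for integral 2-varifolds with $H\in L^2$.
* **Dimensions $n\ge3$ with $H\in L^n$.** Bi-Hölder parametrizations follow from work of Menne [12] and Reifenberg's theorem [14]; see the discussion in [2].
* **Dimensions $n\ge3$ under other hypotheses.** Martino and Rivière [11] construct bi-Lipschitz harmonic coordinates when $n$ is even and $A$ is small in $W^{n/2-1,2}$. Their method rests on a bound in the Lorentz space $L^{(n,2)}\subsetneq L^n$. Toro [18] and G. David–Toro [4] require square-summable flatness. Other criteria concern conformally flat metrics [3] or assume a suitable flat coframe [8].

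To my knowledge the question was open for every $n\ge3$, even for graphs.

### New results

Open balls are written $B(x,r)$ and $B_r=B(0,r)$ in $\mathbb R^N$, and $\mathbb D_r$ in $\mathbb R^n$. We identify an $n$-dimensional subspace $P$ with its orthogonal projection and put $P^\perp=I-P$. For $x\in S\subset\mathbb R^N$ let
$$\beta(x,r)=\min_P\ \sup\{|P^\perp(y-x)|/r:\ y\in S\cap B(x,r)\}.$$

**Theorem A.** *Let $2\le n<N$. There are $\varepsilon_0,C>0$, depending only on $n,N$, with the following property. Let an integral $n$-varifold in $B_8$ have weight $\mu$, support $S\ni0$ and generalized mean curvature $H$, with*
$$\mu(B_8)\le(1+\varepsilon_0)\,\omega_n8^n,\qquad \|H\|_{L^n(\mu)}\le\varepsilon_0. \tag{1}$$
*Put $\varepsilon=\|H\|_{L^n(\mu)}+\beta(0,2)$. Then there is a $(1+C\varepsilon^2)$-bi-Lipschitz map $f:\mathbb D_{1/20}\to S$ with $f(0)=0$ whose image contains $S\cap B_{1/21}$. The metric $g=Df^TDf$ is continuous, and*
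$$\|g-I\|_{L^\infty}+\|Dg\|_{L^n}\le C\varepsilon^2,\qquad \|D^2f\|_{L^n}\le C\varepsilon .$$

Here $\varepsilon\to0$ as $\varepsilon_0\to0$, by Lemma 4. The theorem includes the critical Calderón–Zygmund estimate $\|A\|_{L^n(S\cap B_{1/21})}\le C\varepsilon$.

**Theorem B.** *Let $n\ge2$ and let $v\in W^{2,n}_{\rm loc}(\Omega)$ be real valued, with $\Omega\subset\mathbb R^n$ open. Near each of its points, the graph of $v$ has bi-Lipschitz $W^{2,n}$ parametrizations with constant arbitrarily close to $1$. If $\Omega=\mathbb R^n$ and $\|D^2v\|_{L^n}$ is small, the whole graph is $(1+C\|D^2v\|_{L^n}^2)$-bi-Lipschitz to $\mathbb R^n$.*

**Theorem C.** *Let $F:M^n\to\mathbb R^N$, $n\ge2$, be a smooth complete connected immersion with $\|A\|_{L^n}\le\varepsilon_1(n,N)$. Then $F$ is a proper embedding. Moreover $F(M)=f(\mathbb R^n)$, where $f$ is $(1+C\|A\|_{L^n}^2)$-bi-Lipschitz and $\|D^2f\|_{L^n}\le C\|A\|_{L^n}$.*

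These results rest on a new parametrization criterion. Call $S$ *$\delta$-flat at $(x,r)$* if, for some $P$, the set $S\cap B(x,r)$ lies within $\delta r$ of $x+P$, and $(x+P)\cap B(x,r)$ lies within $\delta r$ of $S$.

**Theorem D.** *Given $1\le n<N$ and $\alpha>0$, there are $\delta_0,C>0$ with the following property. Let $S\ni0$ be closed and $E=S\cap\overline B_{1/4}$. Suppose $S$ is $\delta_0$-flat at $(x,r)$ for all $x\in E$ and $r\le1$. Suppose that for some Borel measure $\nu$ of mass at most $1$ and some $0<\varepsilon\le\delta_0$,*
$$\sum_{j\ge0}\Big(\beta(x,2^{-j})-\varepsilon\,\nu\big(B(x,2^{-j})\big)^\alpha\Big)_+^2\le\varepsilon^2\qquad\text{for all }x\in E. \tag{2}$$
*Then there is a $(1+C\varepsilon^2)$-bi-Lipschitz map $f:\mathbb D_{1/10}\to S$ with $f(0)=0$ whose image contains $S\cap B_{1/11}$.*

For $\nu=0$, condition (2) is the square-summability condition of [18, 4]. That condition does not follow from $L^n$ curvature bounds. For $n\ge3$, the function $|y|\,|\log|y||^{-1/2}$ is in $W^{2,n}$ near $0$, but its graph has $\beta(0,2^{-j})^2\approx1/j$.

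For the last result, let $\mathcal K(x_0,\dots,x_{n+1})$ be the $(n+1)$-volume of the simplex with these vertices, divided by the $(n+2)$-th power of its diameter. A set $M$ is *linearly locally contractible* (LLC) if, for some $C$, all $x\in M$ and all small $r$, the set $M\cap B(x,r)$ contracts in $M\cap B(x,Cr)$.

David and Vellis [5] proved that a compact LLC $n$-manifold with $\int_{M^{n+2}}\mathcal K^p<\infty$ is $C^1$ if $p>n(n+2)$. They gave counterexamples to parametrization below this exponent, and asked whether local quasisymmetric, or even bi-Lipschitz, parametrizations exist at it.

**Theorem E.** *A compact LLC topological $n$-manifold $M\subset\mathbb R^N$ with $\int_{M^{n+2}}\mathcal K^{n(n+2)}\,d(\mathcal H^n)^{\otimes(n+2)}<\infty$ admits local bi-Lipschitz parametrizations by $\mathbb R^n$, with constants arbitrarily close to $1$.*

### Method

We follow the scheme by which Kuwert, Lamm and Li [10, §4] pass from bounds on $H$ to bounds on $A$ when $p>n=2$. A blow-up produces a minimal surface, and a density bound forces it to be a plane. This gives graph charts of definite size. In those charts the mean curvature system is a small linear perturbation of Laplace's equation.

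At $p=n$ graph charts need not exist. The graph of the $W^{2,n}$ function $y_1s\sin s$, where $s=\log|\log|y||$, is not a Lipschitz graph over any plane near $0$ (compare [17]). Theorem D supplies the replacement charts.

We construct these charts scale by scale, as in [14, 18, 4], with two new features. At each step the metric is kept *exactly* unchanged at the points of a net. The nets are placed where $\nu$ concentrates, so a point picks up distortion only when the mass around it drops by a fixed factor. This choice is analogous to the heavy-path decomposition of a tree [16].

## 2. Three elementary lemmas

**Lemma 1.** *Let $S$ be $\delta$-flat at $(x,r)$, with $\delta$ small depending on $n$. If $|P^\perp(y-x)|\le br$ and $|Q^\perp(y-x)|\le br$ on $S\cap B(x,r)$, then $|P-Q|\le Cb$.*

*Proof.* Let $e_1,\dots,e_n$ be an orthonormal basis of the plane in the definition of flatness. Choose $y_i\in S$ within $\delta r$ of $x+re_i/2$. The matrix with columns $(y_i-x)/r$ has least singular value at least $1/4$. So its range $R$ satisfies $|P-R|=|P^\perp R|\le Cb$, and likewise $|Q-R|\le Cb$. ∎

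**Lemma 2.** *Let $a_k,p_k,\vartheta_k\ge0$, with $p_k$ nonincreasing and $a_{k+1}\le\frac12a_k+p_k+\vartheta_k$. Then*
$$\sum_{k\ge j}(a_k-2p_k)_+^2\le C\Big(a_j^2+p_j^2+\sum_{k\ge j}\vartheta_k^2\Big).$$

*Proof.* The sequence $b_k=(a_k-2p_k)_+$ satisfies $b_{k+1}\le\frac12b_k+2(p_k-p_{k+1})+\vartheta_k$. Iterate, apply Young's convolution inequality, and use $\sum_{k\ge j}(p_k-p_{k+1})\le p_j$. ∎

**Lemma 3 (nets adapted to a measure).** *Let $E\subset\mathbb R^N$ be bounded, $\nu$ a finite measure, $\alpha>0$, and $r_k=\lambda^k$ with $0<\lambda\le1/2$. Put $p_k(x)=\nu(B(x,r_k))^\alpha$. There are maximal $r_k$-separated sets $Z_k\subset E$, $k\ge1$, such that $d_k=\operatorname{dist}(\cdot,Z_k)$ satisfies*
$$\sum_{k>j}p_k(x)\big(d_k(x)/r_k\big)^{1/2}\le C(\alpha,\lambda)\,p_j(x)\qquad(x\in E,\ j\ge0).$$

*Proof.* Write $m_k(x)=\nu(B(x,r_k))$. For $0\le\ell\le k$ set
$$E_{k,\ell}=\{x\in E:\ m_{k+\ell}(x)>\tfrac12m_{k-1}(x)\}.$$
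These sets decrease in $\ell$. Choose a maximal $r_k$-separated subset of $E_{k,k}$. Extend it successively to maximal $r_k$-separated subsets of $E_{k,k-1},\dots,E_{k,0},E$, and call the result $Z_k$.

If $x\in E_{k,\ell}$, there is $z\in Z_k\cap E_{k,\ell}$ with $|x-z|<r_k$. The balls $B(x,r_{k+\ell})$ and $B(z,r_{k+\ell})$ both lie in $B(x,r_{k-1})\cap B(z,r_{k-1})$. Their masses add up to more than $\frac12(m_{k-1}(x)+m_{k-1}(z))$, so they intersect. Hence
$$d_k(x)\le2\lambda^\ell r_k\qquad\text{for }x\in E_{k,\ell}.$$

If $x\notin E_{k,k}$, let $\ell$ be least with $x\notin E_{k,\ell}$. Then $d_k(x)\le2\lambda^{\ell-1}r_k$ and $(1-2^{-\alpha})p_{k-1}\le p_{k-1}-p_{k+\ell}$ at $x$. In all cases, therefore,
$$p_k(d_k/r_k)^{1/2}\le C\lambda^{k/2}p_k+C\sum_{\ell\ge0}\lambda^{\ell/2}(p_{k-1}-p_{k+\ell}).$$
Sum over $k>j$, using $\sum_{k>j}(p_{k-1}-p_{k+\ell})\le(\ell+1)p_j$. ∎

## 3. Proof of Theorem D

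Fix $\lambda\in2^{-\mathbb N}$, sufficiently small in terms of $n,N$; any such $\lambda$ will do. Put $r_k=\lambda^k$ and $\kappa=\lambda^{3/4}\le1/2$. We use (2) only at the scales $r_k$. Constants denoted $C_0$ depend only on $n,N$. Other constants, and $\delta_0$, may also depend on $\alpha,\lambda$.

For $x\in E$ let $\beta_k(x)=\beta(x,r_k)\le2\varepsilon$, with optimal plane $P_k(x)$. Define
$$a_0(x)=\varepsilon,\qquad a_k(x)=\kappa a_{k-1}(x)+\beta_{k-1}(x). \tag{3}$$
Then $a_k\le4\varepsilon$, $a_{k-1}\le Ca_k$ and $\beta_k\le Ca_k$.

If $x,z\in E$ and $|z-x|\le4r_k$, then $P_{k-1}(x)$ is a competitor for $\beta_k(z)$, with height at most $2\beta_{k-1}(x)r_{k-1}$. Lemma 1 gives
$$|P_k(z)-P_{k-1}(x)|\le C_0\beta_{k-1}(x)/\lambda. \tag{4}$$
Applied at $(x,1/2)$, it also gives $|P_0(x)-P_0(0)|\le C_0\varepsilon$.

### Step 1. The construction

We obtain $f^{-1}$ as a limit of smooth maps $u_k:\mathbb R^N\to\mathbb R^n$. Let $u_0$ be the projection onto $P_0(0)\cong\mathbb R^n$. Write
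$$G_k=Du_k\,Du_k^T,\qquad \Delta_k=G_k-G_{k-1}.$$

Take $Z_k$ from Lemma 3. For $z\in Z_k$ choose $\eta_z\in C_c^\infty(B(z,3r_k))$ such that:

* $|D^i\eta_z|\le C_0r_k^{-i}$ for $i\le2$;
* $\sum\eta_z=1$ on the $2r_k$-neighbourhood of $Z_k$;
* near $z$ we have $\eta_z=1$, and all other $\eta_{z'}$ vanish.

For example, start with a standard partition $\tilde\eta_z$ and put $\eta_z=\chi_z+(1-\sum\chi_{z'})\tilde\eta_z$, where $\chi_z$ is a cutoff supported in $B(z,r_k/2)$.

Given $u_{k-1}$, put $L_z=Du_{k-1}(z)$ and $P_z=P_k(z)$, and define
$$K_z=(L_zL_z^T)^{1/2}(L_zP_zL_z^T)^{-1/2}L_zP_z-L_z,$$
$$w_k(y)=\sum_{z\in Z_k}\eta_z(y)K_z(y-z),\qquad u_k=u_{k-1}+w_k.$$
We have $Du_k(z)=L_z+K_z$ and $(L_z+K_z)(L_z+K_z)^T=L_zL_z^T$. Thus
$$\Delta_k=0\quad\text{on }Z_k. \tag{5}$$

We prove by induction that $u_k$ is defined and that, for all $x\in E$,
$$\sigma_k(x):=r_k\sup_{B(x,r_k)}|D^2u_k|+|Du_k(x)P_k(x)^\perp|\le C_1a_k(x), \tag{6}$$
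$$|G_k(x)-I|\le1/4. \tag{7}$$
Both hold for $k=0$ if $C_1\ge C_0$. Assume them up to $k-1$. By (4) and (6), $|L_zP_z^\perp|\le C\varepsilon$. Since
$$L_zL_z^T-L_zP_zL_z^T=(L_zP_z^\perp)(L_zP_z^\perp)^T,$$
the matrix $K_z$ is defined for small $\varepsilon$, and
$$|K_z+L_zP_z^\perp|\le C_0|L_zP_z^\perp|^2. \tag{8}$$

### Step 2. Proof of (6)

Fix $x\in E$ and write
$$r=r_k,\quad P=P_k(x),\quad L=Du_{k-1}(x),\quad t=\sigma_{k-1}(x),\quad e=\lambda t+\beta_{k-1}(x)/\lambda .$$
For small $\varepsilon$ we have $t\le\lambda$ and $e\le1$.

At most $C_0$ points $z$ contribute to $w_k$ on $B(x,r)$, and they satisfy $|z-x|<4r$. For these points, (4) and the definition of $t$ give
$$|L_z-L|+|P_z-P|+r^{-1}|P^\perp(z-x)|\le C_0e,\qquad |L_zP_z^\perp|\le t+C_0e. \tag{9}$$
As $t^2\le\lambda t\le e$, (8) yields $|K_z+LP^\perp|\le C_0e$. On $B(x,r)$,
$$w_k(y)=-LP^\perp(y-x)+\sum_z\eta_z(y)\Big[(K_z+LP^\perp)(y-z)+LP^\perp(z-x)\Big].$$
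Each bracket is affine, of size at most $C_0er$ and slope at most $C_0e$. Hence $r|D^2w_k|\le C_0e$ on $B(x,r)$, and $|Du_k(x)-LP|\le C_0e$. It follows that
$$\sigma_k(x)\le C_0\lambda\,\sigma_{k-1}(x)+C_0\beta_{k-1}(x)/\lambda .$$
Choose $\lambda$ with $C_0\lambda\le\kappa$, and then $C_1\ge C_0/\lambda$. Now (6) follows from (3).

### Step 3. Proof of (7)

Keep this notation and put $a=a_k(x)$, so that $t+e\le Ca$. By (8) and (9),
$$|K_z|\le Ca,\qquad |K_zP|\le Ca^2.$$
Let $y$ lie in the convex hull of $S\cap B(x,r)$. Then $|P^\perp(y-z)|\le Car$, so $|K_z(y-z)|\le Ca^2r$. Differentiating the definition of $w_k$, we find at $y$
$$|w_k|\le Ca^2r,\qquad |Dw_k|+r|D^2w_k|\le Ca,\qquad r|D^2w_k(P\,\cdot,P\,\cdot)|\le Ca^2. \tag{10}$$
Also $|Du_{k-1}|\le C$ and $r|D^2u_{k-1}|+|Du_{k-1}P^\perp|\le Ca$ at $y$. Now
$$\Delta_k=Dw_kDu_{k-1}^T+Du_{k-1}Dw_k^T+Dw_kDw_k^T.$$
Up to an error $O(a^2|v|/r)$, the derivative $\partial_v\Delta_k$ therefore equals $(\partial_vDw_k)P\,Du_{k-1}^T$ plus its transpose. By (10),
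$$|\partial_v\Delta_k(y)|\le Cr_k^{-1}a_k(x)\big(a_k(x)|v|+|P_k(x)^\perp v|\big). \tag{11}$$

Now let $y\in E\cap B(x,r_k)$, say $r_{j+1}\le|y-x|<r_j$ with $j\ge k$. Comparing $P_k(x)$ with $P_j(x)$ by (4),
$$|P_k(x)^\perp(y-x)|\le C\varepsilon(1+j-k)|y-x|\le C\varepsilon\,(r_k|y-x|)^{1/2}.$$
The left side is also at most $Ca_k(x)r_k$. Integrating (11) gives, for $y'$ on the segment $[x,y]$,
$$|\Delta_k(y')-\Delta_k(x)|\le C\min\Big\{a_k(x)^2,\ \varepsilon a_k(x)\big(|y-x|/r_k\big)^{1/2}\Big\}. \tag{12}$$

Take $y'=y$ to be a point of $Z_k$ nearest to $x$, and use (5). Either $a_k\le4\varepsilon p_k$ or $a_k\le2(a_k-2\varepsilon p_k)_+$. So at $x$,
$$|\Delta_k|\le C\varepsilon^2p_k(d_k/r_k)^{1/2}+C(a_k-2\varepsilon p_k)_+^2 .$$
Apply Lemma 3 to the first term. Apply Lemma 2 to the second, with the sequences $\varepsilon p_k$ and $\vartheta_k=(\beta_k-\varepsilon p_k)_+$. We obtain, on $E$,
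$$\sum_{j<i\le k}|\Delta_i|\le C\Big(\varepsilon^2p_j+a_j^2+\sum_{i\ge j}(\beta_i-\varepsilon p_i)_+^2\Big), \tag{13}$$
with $C$ independent of $j,k$. For $j=0$, (2) gives $|G_k-I|\le C\varepsilon^2$ on $E$. This proves (7) and closes the induction.

### Step 4. The limit is bi-Lipschitz

By (10), $u_k\to u$ on $E$, with $|u-u_k|\le C\varepsilon^2r_k$. Subtracting a constant from all the maps, assume $u(0)=0$.

Let $x,y\in E$ with $r_{k+1}\le|y-x|<r_k$. Put $v=(y-x)/|y-x|$ and $P=P_k(x)$. Summing (12) over the indices $1,\dots,k$ shows that $G_k=I+O(\varepsilon^2)$ on $[x,y]$. By (6), $|Du_kP^\perp|\le C\varepsilon$ there. So the singular values of $Du_k|_P$ are $1+O(\varepsilon^2)$.

Since $|P^\perp v|\le C\varepsilon$, the vector $\gamma(s)=Du_k(x+s(y-x))v$ has length $1+O(\varepsilon^2)$ for $0\le s\le1$. Its oscillation is $O(\varepsilon)$ by (6). Its mean $\bar\gamma$ therefore satisfies
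$$|\bar\gamma|^2=\int_0^1|\gamma|^2-\int_0^1|\gamma-\bar\gamma|^2=1+O(\varepsilon^2).$$
Hence $|u(y)-u(x)|=(1+O(\varepsilon^2))|y-x|$.

### Step 5. The image contains a disc

By (6) and (10), for $x\in E$ and $y\in E\cap B(x,r_k)$,
$$|u(y)-u(x)-Du_k(x)(y-x)|\le Cr_k\sup_{j\ge k}\sup_Ea_j. \tag{14}$$

Let $\xi\in\mathbb D_{1/10}$, and let $x\in E$ minimize $\rho=|u(x)-\xi|$. Then $|u(x)|<1/5$, so $|x|<1/4$. Suppose $\rho>0$. For large $k$ choose $v\in P_k(x)$ with
$$Du_k(x)v=\frac{r_k}{2\rho}\,(\xi-u(x)).$$
By flatness and Lemma 1, there is $y\in S$ within $C\delta_0r_k$ of $x+v$. This point lies in $E\cap B(x,r_k)$. By (14), $|u(y)-\xi|\le\rho-r_k/2+C\delta_0r_k<\rho$, a contradiction.

So $u(E)\supset\mathbb D_{1/10}$, and $f=u^{-1}|_{\mathbb D_{1/10}}$ has the required properties. ∎

## 4. Blow-up analysis of the varifold

Assume (1), and let $T(y)$ be the approximate tangent plane. By definition,
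$$\int\operatorname{div}_TX\,d\mu=-\int X\cdot H\,d\mu\qquad\big(X\in C_c^1(B_8,\mathbb R^N)\big). \tag{15}$$
We use the following standard facts [1, 15].

**(a)** For small $\|H\|_{L^n}$, the Michael–Simon inequality gives $\|\zeta\|_{L^{n/(n-1)}(\mu)}\le C\|\nabla^T\zeta\|_{L^1(\mu)}$ for $\zeta\in C^1_c$. Hence $\mu(B(x,r))\ge cr^n$ whenever $x\in S$ and $B(x,r)\subset B_8$.

**(b)** Integral varifolds with locally bounded mass and $\|H\|_{L^n}\to0$ subconverge to a stationary integral varifold. By (a), the supports converge locally in Hausdorff distance.

**(c)** A stationary integral varifold in $B_R$ through $0$, of mass at most $\omega_nR^n$, is a flat disc of multiplicity one. There is $\delta_1>0$ such that a stationary integral varifold in $\mathbb R^N$ through $0$, with $\mu(B_R)\le(1+\delta_1)\omega_nR^n$ for all large $R$, is a plane of multiplicity one. Both statements follow from monotonicity and Allard's theorem.

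The next lemma is known (see [12, 2]). We prove it by blowing up at an extremal radius, as in [10].

**Lemma 4.** *Given $\delta>0$, if $\varepsilon_0$ is small enough, then for all $x\in S\cap B_2$ and $r\le2$ the set $S$ is $\delta$-flat at $(x,r)$ and $|\mu(B(x,r))/(\omega_nr^n)-1|\le\delta$.*

*Proof.* Take a sequence of varifolds satisfying (1) with $\varepsilon_0\to0$. By (b) and (c), it subconverges to a disc of multiplicity one.

Fix $0<\delta'<\delta_1$. We claim that eventually $\mu_i(B(x,r))\le(1+\delta')\omega_nr^n$ for all $x\in S_i\cap B_2$ and $r\le4$. Otherwise choose $x_i$ where this fails, and let $\rho_i$ be the supremum of the failing radii. Convergence to the disc forces $\rho_i\to0$.

Rescale about $x_i$ by $\rho_i^{-1}$. A limit is stationary in $\mathbb R^N$ and has area ratios at most $1+\delta'$ at all radii larger than $1$. By (c) it is a plane of multiplicity one. But it gives $\overline B_1$ mass at least $(1+\delta')\omega_n$. This contradiction proves the claim.

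As $\delta'$ is arbitrary, for any $x_i\in S_i\cap B_2$ and $r_i\le2$ the rescalings about $x_i$ by $r_i^{-1}$ have mass at most $(1+o(1))\omega_n2^n$ in $B_2$. By (b) and (c) they subconverge there, with their supports, to a disc of multiplicity one. Both assertions follow. ∎

In particular, by integrality, $\mu=\mathcal H^n\llcorner S$ in $B_2$. Fix $q=3n/4$ and put
$$h(x,r)=r^{1-n/q}\|H\|_{L^q(B(x,r))}\le C\|H\|_{L^n(B(x,r))}.$$
We need two estimates on the balls of Lemma 4.

First, suppose $|P^\perp(y-x)|\le br$ on $S\cap B(x,r)$. Testing (15) with $\zeta^2P^\perp(y-x)$, for a cutoff $\zeta$, gives the Caccioppoli inequality
$$r^{-n}\int_{B(x,r/2)}|T-P|^2\,d\mu\le C\big(b^2+h(x,r)^2\big). \tag{16}$$

Second, every affine map $\psi$ with $|D\psi|\le2$ satisfies
$$\sup_{S\cap B(x,r/2)}|\psi|\le C\Big(r^{-n}\int_{B(x,r)}|\psi|^2d\mu\Big)^{1/2}+Cr\,h(x,r). \tag{17}$$
To see this, take $r=1$ and $t>h(x,1)$. The function $v=(|\psi|^2+t^2)^{1/2}$ is smooth and convex. Testing (15) with $\zeta Dv$, $\zeta\ge0$, gives
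$$\int\nabla^Tv\cdot\nabla^T\zeta\,d\mu\le2\int\frac{|H|}{t}\,v\,\zeta\,d\mu .$$
The potential $|H|/t$ has $L^q$ norm at most $1$, and $q>n/2$. Moser's iteration [7, §8.6], which needs only (a) and the mass bound, gives $\sup_{S\cap B(x,1/2)}v\le C\|v\|_{L^2(B(x,1))}$. Let $t\downarrow h(x,1)$.

**Lemma 5.** *For every sufficiently small $\lambda$ there are $\varepsilon_0$ and $C_2$ such that (1) implies*
$$\beta(x,\lambda r)\le\lambda^{3/4}\beta(x,r)+C_2h(x,r)\qquad(x\in S\cap B_1,\ r\le1).$$

*Proof.* We use harmonic approximation, as in [1, 15]. Suppose the inequality fails along a sequence with $\varepsilon_0\to0$ and $C_2\to\infty$; we omit the index. Normalize so that $x=0$, $r=1$, and $P=\mathbb R^n$ is optimal for $b=\beta(0,1)$. Lemma 4 gives $b\to0$. Since $\beta(0,\lambda)\le b/\lambda$, we have $b>0$ and $h(0,1)=o(b)$. The constants $C$ below do not depend on $\lambda$.

*Lipschitz approximation.* By (16), $\int_{B_{1/2}}|T-P|^2d\mu\le Cb^2$. For a small $\tau=\tau(n,N)$ consider the compact set
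$$\Gamma=\Big\{y\in S\cap\overline B_{1/5}:\ \int_{B(y,s)}|T-P|^2d\mu\le\tau^2s^n\ \text{ for all }s\le\tfrac14\Big\}.$$
Besicovitch's covering theorem gives $\mu(\overline B_{1/5}\setminus\Gamma)\le Cb^2$.

Let $y\in\Gamma$ and $s\le1/2$, and let $Q$ be a plane witnessing $o(1)$-flatness at $(y,s)$. By (16) for $Q$ and the definition of $\Gamma$,
$$|Q-P|\le C\tau+o(1)\le1/10.$$
So $\Gamma$ lies in the graph of a 1-Lipschitz map $\varphi:\mathbb R^n\to P^\perp$, which we may take with $|\varphi|\le b$.

Next let $\xi\in\mathbb D_{1/20}\setminus P\Gamma$, and write $s=\operatorname{dist}(\xi,P\Gamma)=|\xi-Py|$ with $y\in\Gamma$. By (a), $\Gamma$ has points tending to $0$, so $s\le1/20+o(1)$. Flatness at $(y,2s)$ gives $y'\in S\cap B_1$ with $|Py'-\xi|\le s/5$. The ball $B(y',s/2)$ lies in $B_{1/5}$ and projects into the open disc of radius $s$ about $\xi$. It therefore misses $\Gamma$.

By (a), the maximal function of $P_\#(\mu\llcorner(\overline B_{1/5}\setminus\Gamma))$ is then at least $c$ at $\xi$. The weak $(1,1)$ inequality gives $|\mathbb D_{1/20}\setminus P\Gamma|\le Cb^2$.

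*Harmonic limit.* Almost everywhere on $\Gamma$, the plane $T$ is tangent to the graph of $\varphi$. Hence $\int_{\mathbb D_{1/20}}|D\varphi|^2\le Cb^2$. A subsequence of $\varphi/b$ converges weakly in $W^{1,2}(\mathbb D_{1/20})$ and strongly in $L^2$ to some $w$ with $|w|\le1$.

Test (15) with $\zeta(Py)e$, cut off outside $B_{1/2}$, where $\zeta\in C_c^\infty(\mathbb D_{1/20})$ and $e\perp P$. On $\Gamma$, the integrand times the area element is $\nabla\zeta\cdot\nabla(\varphi\cdot e)+O(|D\varphi|^2)$. The two exceptional sets have measure $O(b^2)$. Thus
$$\int\nabla\zeta\cdot\nabla(\varphi\cdot e)=O\big(b^2+h(0,1)\big)=o(b),$$
and $w$ is harmonic.

*Conclusion.* Let $\ell$ be the first-order Taylor polynomial of $w$ at $0$, so $|w-\ell|\le C\lambda^2$ on $\mathbb D_{2\lambda}$. For $\psi(y)=P^\perp y-b\,\ell(Py)$,
$$\int_{B_{2\lambda}}|\psi|^2d\mu\le C\int_{\mathbb D_{2\lambda}}|\varphi-b\ell|^2+Cb^4\le(C\lambda^{n+4}+o(1))b^2.$$
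By (17), $|\psi-\psi(0)|\le(C\lambda^2+o(1))b$ on $S\cap B_\lambda$. Using the graph of $bD\ell$ as a competitor, we get $\beta(0,\lambda)\le(C\lambda+o(1))b$. This is a contradiction if $C\lambda<\lambda^{3/4}$. ∎

## 5. Proof of Theorem A

If $\varepsilon=0$, then $S\cap B_2$ is a flat disc by the constancy theorem. So assume $\varepsilon>0$. Fix $\lambda$ small enough for both Section 3 and Lemma 5, and then take $\varepsilon_0$ small.

**The parametrization.** Set $\nu=\varepsilon^{-n}|H|^n\mu$ and $\alpha=1/n$. On $E=S\cap\overline B_{1/4}$ we have $\beta_0\le4\varepsilon$ and
$$\beta_{k+1}\le\kappa\beta_k+C_2h(\cdot,r_k)\le\kappa\beta_k+C_3\varepsilon p_k. \tag{18}$$
Lemma 2 gives
$$\sum_{k\ge j}(\beta_k-2C_3\varepsilon p_k)_+^2\le C(\beta_j^2+\varepsilon^2p_j^2). \tag{19}$$
By (19) with $j=0$ and Lemma 4, Section 3 applies with a fixed multiple of $\varepsilon$ in place of $\varepsilon$. It produces $u_k$, $u$ and $f:\mathbb D_{1/10}\to S$.

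**Continuity of the metric.** Since $\nu$ has no atoms, $p_j\to0$ uniformly on $E$. By (18) and (3), so do $\beta_j$ and $a_j$. By (13) and (19), $G_k$ converges uniformly on $E$ to a continuous $G$ with $|G-I|\le C\varepsilon^2$.

Let $f$ be differentiable at $\xi$, and put $x=f(\xi)$, $J=Df(\xi)$ and $g=J^TJ$. Apply (14) to $y=f(\xi+r_kv)$ with $|v|\le1/2$. This gives $Du_k(x)J\to I$.

Since $\beta_k\to0$, we also have $P_k(x)^\perp J\to0$. So $P_k(x)\to Jg^{-1}J^T$, which equals $T(x)$ almost everywhere. Finally $Du_k(x)P_k(x)^\perp\to0$ by (6). Therefore
$$Du_k(x)\to g^{-1}J^T,\qquad g^{-1}=G\circ f\quad\text{almost everywhere}. \tag{20}$$
Thus $g$ has a continuous representative, and $|g-I|\le C\varepsilon^2$.

**The derivative of the metric.** Put $W(x)=\varepsilon+\sup_{r\le1}h(x,r)/r$. Since $q<n$, the maximal theorem gives $\|W\|_{L^n(E)}\le C\varepsilon$.

Fix $x=f(\xi)$ as above with $W(x)<\infty$, and let $t_k=r_kW(x)/\varepsilon$. Then $t_0\ge1$ and
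$$h(x,r_k)\le C\varepsilon\min(1,t_k)\le C\varepsilon t_k^{2/3}.$$
As $\kappa<\lambda^{2/3}$, induction in (18) and (3) gives
$$a_k(x)\le C\varepsilon\min(1,t_k^{2/3}).$$
By (4), $|P_k(x)-T(x)|\le C\sum_{j\ge k}a_j(x)\le C\varepsilon t_k^{2/3}$. Now apply (11) at $y=x$ with $v\in T(x)$, and sum:
$$\sum_k|D(\Delta_k\circ f)(\xi)|\le C\varepsilon W(x)\sum_k\min(t_k^{-1/3},t_k^{1/3})\le C\varepsilon W(x).$$
Since $g^{-1}=I+\sum_k\Delta_k\circ f$, we conclude that $g\in W^{1,n}$ and $\|Dg\|_{L^n}\le C\varepsilon^2$.

Let $\iota=Du_0^T$ be the inclusion of $\mathbb R^n$. By (10) and (20),
$$|J-\iota|\le C\varepsilon^2+C\sum_ka_k(x)\le CW(x).$$
Hence $\|Df-\iota\|_{L^n}\le C\varepsilon$.

**The mean curvature system.** Let $\zeta\in C_c^\infty(\mathbb D_{1/10})$ and $e\in\mathbb R^N$. Choose $\chi\in C_c^\infty(B_{1/4})$ equal to $1$ on $B_{1/5}$, and test (15) with $\chi\,\zeta(u_k)e$. For large $k$, the function $\zeta(u_k)$ vanishes near $E\setminus B_{1/5}$. By (20), dominated convergence and the area formula,
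$$\partial_i(c^{ij}\partial_jf)=\sqrt{\det g}\;H\circ f\quad\text{weakly},\qquad c^{ij}=\sqrt{\det g}\,g^{ij}.$$
Since $c^{ij}\in W^{1,2}$ and $Df\in L^\infty$, difference quotients give $f\in W^{2,2}_{\rm loc}$. Thus
$$c^{ij}\partial_{ij}f=\sqrt{\det g}\;H\circ f-(\partial_ic^{ij})\partial_jf ,$$
and the right side has $L^n$ norm at most $C\varepsilon$. The coefficients are continuous, so $f\in W^{2,n}_{\rm loc}$ by [7, Lemma 9.16].

Since $|c^{ij}-\delta^{ij}|\le C\varepsilon^2$, we may use the perturbative Calderón–Zygmund estimate
$$\|D^2v\|_{L^n(\mathbb D_{1/20})}\le C\big(\|c^{ij}\partial_{ij}v\|_{L^n(\mathbb D_{1/10})}+\|Dv\|_{L^n(\mathbb D_{1/10})}\big).$$
This is [10, Lemma 4.5], whose proof by cutting off and absorbing works in every dimension. Taking $v(\xi)=f(\xi)-\iota\xi$ completes the proof. ∎

## 6. Applications

### Proof of Theorem B

Translate and rescale so that $v(0)=0$ and $e=\|D^2v\|_{L^n(\mathbb D_8)}$ is small.

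For smooth functions, $|H|\le C|D^2v|(1+|Dv|^2)^{-1/2}$. Hence the graph satisfies
$$\Big|\int\operatorname{div}_TX\,d\mu\Big|\le Ce\,\|X\|_{L^{n/(n-1)}(\mu)}\qquad(X\in C^1_c(B_8,\mathbb R^{n+1})).$$
Mollifications of $v$ converge locally uniformly and in $W^{2,n}_{\rm loc}$, so this inequality passes to $v$. Its graph is therefore an integral varifold with $\|H\|_{L^n}\le Ce$.

Let $\xi$ be the mean of $Dv$ on $\mathbb D_8$. The Sobolev–Poincaré and Morrey inequalities give
$$\|Dv-\xi\|_{L^{2n}(\mathbb D_8)}+\sup_{\mathbb D_8}|v(y)-\xi\cdot y|\le Ce.$$
So $\beta(0,2)\le Ce$. Over $U=\{y:(y,v(y))\in B_8\}$, the graph of $\xi\cdot y$ lies in $B_{8+Ce}$. Consequently
$$\mu(B_8)\le\sqrt{1+|\xi|^2}\,|U|+Ce\le\omega_n8^n+Ce.$$
Theorem A applies with $\varepsilon\le Ce$. For the global statement, apply this on balls of radius tending to infinity and use Arzelà–Ascoli. ∎

### Proof of Theorem C

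We run the minimal-radius argument of [10], with bi-Lipschitz charts in place of graphs. Put $e=\|A\|_{L^n}$, and fix $0<\delta<1/10$ with $(1+\delta)^{2n}\le1+\varepsilon_0$.

For $t\le\delta$, a *$t$-chart of radius $r$ at $p$* is a continuous map $\Phi:\mathbb D_r\to M$ such that $\Phi(0)=p$ and $F\circ\Phi$ is $(1+t)$-bi-Lipschitz. Such a map is $(1+t)$-Lipschitz and, by invariance of domain, open. Its image contains the intrinsic ball $B^M(p,r/2)$. For $p'$ in that ball,
$$|F(p')-F(p)|\ge(1+t)^{-2}d(p,p').$$
Let $R(p)$ be the supremum of the radii of $\delta$-charts at $p$. It is locally bounded away from zero.

*Step 1. Charts improve.* Let $\Phi$ be a $\delta$-chart of radius $r$ at $p$. The tangent plane satisfies $\|D(T\circ\Phi)\|_{L^n}\le Ce$. So $\|T\circ\Phi-P\|_{L^{2n}}\le Cer^{1/2}$ for some plane $P$. By Morrey's inequality for $P^\perp F\circ\Phi$, the set $F(\Phi(\mathbb D_r))$ lies within $Cer$ of $F(p)+P$.

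The part of this set in $B(F(p),r/2)$ is properly embedded, with area ratio at most $(1+\delta)^{2n}$. Theorem A gives a $Ce^2$-chart $\Phi'$ of radius $cr$ at $p$, with image inside that of $\Phi$, and $\|D^2(F\circ\Phi')\|_{L^n}\le Ce$.

*Step 2. Let $\Lambda=2000$. For small $e$, there is no $p$ with $R(p)<\infty$ and $R\ge R(p)/2$ on $B^M(p,\Lambda R(p))$.*

Otherwise take a sequence of such examples with $e\to0$, scaled so that $R(p)=1$. By Step 1, every point of $B^M(p,\Lambda)$ has an $o(1)$-chart of a fixed radius $c$. Composed with $F$, each such chart is $o(1)$-close to an affine isometry.

A minimizing geodesic between two points of $U=B^M(p,\Lambda/2)$ stays in $B^M(p,\Lambda)$. Divide it into $\lceil8\Lambda/c\rceil$ equal pieces. Up to a factor $1+o(1)$, the map $F$ preserves distances between division points one or two steps apart. So consecutive chords make an angle $o(1)$, and $F$ is $(1+o(1))$-bi-Lipschitz on $U$.

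Hence $\Sigma=F(U)\cap B(F(p),\Lambda/4)$ is properly embedded in that ball, and its area ratios at radii below $c/4$ are at most $1+o(1)$. The planes of charts centred less than $c/4$ apart differ by $o(1)$. By chaining, $\Sigma$ lies within $o(1)$ of a single plane.

Any weak limit of the area measures is thus supported on a plane and has density at most one. So Theorem A applies in $B(F(p),\Lambda/8)$ with $\varepsilon=o(1)$. It gives $R(p)\ge\Lambda/1280>1$, a contradiction.

*Step 3.* Suppose $R(p_0)<\infty$. Step 2 gives points with $d(p_i,p_{i+1})<\Lambda R(p_i)$ and $R(p_{i+1})<R(p_i)/2$. They converge by completeness, while $R(p_i)\to0$. This is impossible, so $R\equiv\infty$.

Step 1 and Arzelà–Ascoli now give a $Ce^2$-chart $\Phi:\mathbb R^n\to M$ with $\|D^2(F\circ\Phi)\|_{L^n}\le Ce$. Its image contains every intrinsic ball, so it is onto. Take $f=F\circ\Phi$. ∎

### Proof of Theorem E

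We use two known facts about a compact LLC $n$-manifold $M\subset\mathbb R^N$. For $x\in M$ and small $r$, with constants depending on $M$:

* $\mathcal H^n(M\cap B(x,r))\ge cr^n$ (see [9]);
* $M$ is $C\beta(x,2r)$-flat at $(x,r)$ ([5, Theorem 1.3]).

Let $p=n(n+2)$ and $\nu_0(U)=\int_{(U\cap M)\times M^{n+1}}\mathcal K^p$. This is a finite measure without atoms.

Suppose $b=\beta(x,r)>0$. Starting from $x_0=x$, choose $x_1,\dots,x_{n+1}\in M\cap B(x,r)$, each at distance at least $br/2$ from the affine span of its predecessors. Their simplex has volume at least $c(br)^{n+1}$. Moving each vertex by at most $c'b^{n+1}r$ preserves half this lower bound.

Hence $\mathcal K\ge cb^{n+1}/r$ on a product set of measure at least $c(b^{n+1}r)^p$. This gives
$$\beta(x,r)\le C\nu_0(B(x,2r))^\alpha,\qquad \alpha=\frac1{2(n+1)p}.$$
So $\beta(x,r)\to0$ uniformly as $r\to0$, and $M$ is $\delta_0$-flat at all small scales.

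Rescale a small ball about any point of $M$ to $B_4$. Let $\nu$ be the normalized restriction of $\nu_0$ to that ball, or zero if the restriction vanishes. Then
$$\beta(x,r)\le\varepsilon\,\nu(B(x,2r))^\alpha\qquad(x\in E,\ r\le1),$$
with $\varepsilon$ as small as we wish. The differences $\nu(B(x,2^{1-j}))^\alpha-\nu(B(x,2^{-j}))^\alpha$ are nonnegative and sum to at most $1$. So (2) holds, and Theorem D applies. ∎
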